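# The triangular Hilbert transform and a trilinear form related to the Carleson theorem: the full open Banach range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kovač bounded a Walsh model of the two-dimensional bilinear Hilbert transform at the exponents $(2,4,4)$. We prove that it is bounded for all $1<p_i<\infty$ with $\sum 1/p_i=1$. We deduce this from the same statement for the dyadic triangular Hilbert form. We also prove the statement for the Euclidean triangular form, in every dimension and for every Mikhlin kernel. For the triangular Hilbert transform and its dyadic model, previously bounded only at $(3,3,3)$, this range is sharp.

## 1. Results

Call $(p_0,p_1,p_2)$ a *Banach triple* if $1<p_i<\infty$ and $\sum 1/p_i=1$, and put $p^*=\max p_i$. Let $\oplus$ be binary addition without carries, and let $\mathbf h_I$ be the $L^\infty$-normalized Haar function.

For a dyadic square $S\subset[0,1)^2$ of side $2^{-k}$ put
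$$\Lambda_{\mathrm W,S}(F_1,F_2,F_3)=4^k\int_S\int_{[0,2^{-k})^2}F_1(x\oplus s,y\oplus t)F_2(x\oplus t,y)F_3(x,y)\,\mathbf h_{[0,2^{-k})}(t)\,ds\,dt\,dx\,dy .$$
The form studied in [K1] is $\Lambda_{\mathrm W}=\sum_S\Lambda_{\mathrm W,S}$.

**Theorem 1.** There is an absolute constant $C$ such that, for every Banach triple,
$$\sum_S|\Lambda_{\mathrm W,S}(F_1,F_2,F_3)|\le C(p^*)^5\|F_1\|_{L^{p_1}}\|F_2\|_{L^{p_2}}\|F_3\|_{L^{p_0}}.$$

Let $\mathcal Q_k$ be the set of triples $Q=(I_0,I_1,I_2)$ of dyadic subintervals of $[0,1)$ of length $2^{-k}$ with $0\in I_0\oplus I_1\oplus I_2$. For $Q\in\mathcal Q_k$ put
$$\Lambda_Q(F,G,H)=2^k\iiint F(x,y)G(y,z)H(z,x)\,\mathbf h_{I_0}(x)\mathbf h_{I_1}(y)\mathbf h_{I_2}(z)\,dx\,dy\,dz .$$

**Theorem 2.** For every Banach triple,
$$\sum_{k\ge0}\sum_{Q\in\mathcal Q_k}|\Lambda_Q(F,G,H)|\le C(p^*)^5\|F\|_{L^{p_0}}\|G\|_{L^{p_1}}\|H\|_{L^{p_2}}.$$

A *Mikhlin kernel* is a tempered distribution $K$ on $\mathbb R^d$ whose Fourier transform is a function satisfying $|\partial^\alpha\widehat K(\xi)|\le|\xi|^{-|\alpha|}$ for $\xi\ne0$ and $|\alpha|\le d+9$. For Schwartz functions $F,G,H$ on $\mathbb R^{2d}$ put
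$$\Lambda_K(F,G,H)=\langle K,\Theta\rangle,\qquad \Theta(t)=\iint F(x,y)\,G(y,t-x-y)\,H(t-x-y,x)\,dx\,dy .$$
The case $d=1$, $K=\mathrm{p.v.}\,1/(\pi t)$ is the triangular Hilbert transform.

**Theorem 3.** For every $d\ge1$, every Mikhlin kernel and every Banach triple,
$$|\Lambda_K(F,G,H)|\le C_d(p^*)^6\|F\|_{L^{p_0}}\|G\|_{L^{p_1}}\|H\|_{L^{p_2}}.$$

**Corollary 4.** Let $A_1,A_2:\mathbb R^d\to\mathbb R^n$ be linear maps with $\ker A_1\cap\ker A_2=\{0\}$. For every Mikhlin kernel, every Banach triple and all Schwartz functions $f_i$,
$$\Big|\iint f_0(w)f_1(w+A_1t)f_2(w+A_2t)K(t)\,dw\,dt\Big|\le C_d(p^*)^6\prod_i\|f_i\|_{L^{p_i}}.$$
The constant does not depend on $n$, $A_1$ or $A_2$.

Theorem 2, and Theorem 3 for the Hilbert kernel, fail on the whole boundary of the Banach range (Section 6).

### Previous results

Demeter and Thiele [DT] studied the case $d=n=2$ of Corollary 4. They obtained bounds for $2<p_i<\infty$ for most pairs $A_1,A_2$, with constants depending on the pair. Their remaining case is the twisted paraproduct, treated by Kovač [K2]. Higher-dimensional forms are classified in [BDL]. For uniform bounds when $d=n=1$, see [UW] and its references.

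Demeter [De] bounded $\Lambda_{\mathrm W}$ for $2<p_i<\infty$. Kovač [K1] added the bound on $L^2\times L^4\times L^4$.

Kovač, Thiele and Zorin-Kranich [KTZ] bounded the dyadic triangular form when one input has a special structure. For general inputs, the bounds of [DKT] grow with the number of scales.

The strongest results I know for general inputs are in the 2026 preprints of OpenAI. Theorem 2 at $(3,3,3)$ is proved in [O2]. The triangular Hilbert transform is bounded at $(3,3,3)$ in [O1], and [O1, O3] give maximal and variational estimates at that point.

The present paper passes from that point to all Banach triples, including those with an exponent close to $1$. It also treats general kernels in all dimensions. We do not extend the maximal or variational estimates, and we do not improve the numerical constants of [K1, O2].

### Method and credit

Telescoping of energies for such forms goes back to [K1, K2], Gaussian telescoping to [Du], and the trace formulation to [KTZ]. From [O1, O2] we take the following ideas:

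- matrix energies attached to the vertices of the triangle;
- the conditional Jensen argument in the dyadic model;
- splitting a trace according to the largest singular value;
- heat flow with one narrowed Gaussian, integrated by parts in the centres.

We add three ingredients. First, scale-dependent weights make the function of smallest support a bounded operator and transfer its smallness to the other two functions. Second, matrix entropies replace the cubic energies of [O1, O2], so that only logarithms are lost. Third, a family of resolvent energies, combined with Bernstein's inequality, controls the terms that the entropies miss. No result of the papers above is assumed.

## 2. Finite-dimensional estimates

All constants in this section are absolute. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. In matrix products, vectors act as diagonal matrices, extended by zero where necessary.

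### 2.1. States

Let $V_0,V_1,V_2$ be finite sets. Let $F,G,H$ be real matrices on $V_0\times V_1$, $V_1\times V_2$, $V_2\times V_0$, with entries in $[-1,1]$. Fix
$$0<\delta\le\tfrac12,\qquad \kappa=\delta^2,\qquad L=\log(e/\delta).$$

A *state* consists of positive vectors $\mu_i$ on $V_i$, each of total mass at most $1$, and weights $a:V_0\to[\delta,2]$ and $b:V_1\to[\delta,2]$. It is *admissible* if, for all $x$ and $y$,
$$\sum_y|F(x,y)|\mu_1(y)\le2a(x),\qquad \sum_x|F(x,y)|\mu_0(x)\le2b(y).$$
Put
$$X=(\mu_0/a)^{1/2}F(\mu_1/b)^{1/2},\qquad Y=(b\mu_1)^{1/2}G\mu_2^{1/2},\qquad Z=\mu_2^{1/2}H(a\mu_0)^{1/2}.$$
By Schur's test, $\|X\|\le2$ at admissible states. Set $W_{01}=\kappa X$, $W_{12}=Y$, $W_{20}=Z$ and $W_{ji}=W_{ij}^T$.

A *direction* is a tuple $(\dot\mu_0,\dot\mu_1,\dot\mu_2,\dot a,\dot b)$. Let $D_0,D_1,D_2,D_a,D_b$ be the derivatives along its five components, with the direction held constant. Put
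$$h_i=\frac{\dot\mu_i}{\mu_i},\qquad k_a=\frac{\dot a}a,\qquad k_b=\frac{\dot b}b,\qquad \Phi=\sum\frac{\dot a^2}{a}\mu_0+\sum\frac{\dot b^2}{b}\mu_1 .$$
Until Section 5, the letters $w,w'$ range over $\{a,b\}$. We call the four pairs $(w,i)=(a,1),(a,2),(b,0),(b,2)$ *good*.

Since $\kappa^2\le\delta^3$, every state satisfies
$$\sum_vW_{0j}(x,v)^2\le a(x)\mu_0(x)\quad(j\neq0),\qquad \sum_vW_{1j}(y,v)^2\le b(y)\mu_1(y)\quad(j\neq1).\tag{1}$$
Consequently
$$\|W_{ij}\|_2^2\le2,\qquad \|k_aW_{0j}\|_2^2\le\Phi,\qquad\|k_bW_{1j}\|_2^2\le\Phi.\tag{2}$$
The *mass* $\mathfrak m=\sum_{i<j}\|W_{ij}\|_2^2$ satisfies
$$\mathfrak m\le\sum|F|\mu_0\mu_1+\delta\sum|G|\mu_1\mu_2+\delta\sum|H|\mu_2\mu_0+\omega,\tag{3}$$
where $\omega=\sum(a-\delta)\mu_0+\sum(b-\delta)\mu_1$.

The setup has a *mirror symmetry*. It interchanges $V_0$ with $V_1$ and $a$ with $b$, and replaces $(X,Y,Z)$ by $(X^T,Z^T,Y^T)$.

### 2.2. Entropies

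For $0<\eta\le\kappa^4$ put $\ell=\log(e/\eta)$ and
$$\phi(t)=\phi_\eta(t)=(t+\eta)\log(1+t/\eta)-t .$$
On $[0,4]$ we have $0\le\phi'\lesssim\ell$, $0\le\phi(t)\lesssim\ell t$ and $\eta\phi'(t)^2\le t$.

Let $B$ be positive semidefinite. Since $\phi'(B)=\int_\eta^\infty(t^{-1}-(B+t)^{-1})\,dt$, the Hessian of $\operatorname{tr}\phi$ at $B$ is the inner product
$$\langle M,M'\rangle_B=\int_\eta^\infty\operatorname{tr}\big((B+t)^{-1}M(B+t)^{-1}M'\big)\,dt$$
on symmetric matrices. We use three of its properties, with $M,N$ symmetric:
$$\|M\|_{B'}^2\le c\|M\|_B^2\qquad\text{if }B\le cB',\ c\ge1;\tag{4}$$
$$|\operatorname{tr}MN|^2\le\|M\|_B^2\operatorname{tr}\big((B+\eta)N^2\big);\tag{5}$$
$$\|AW^T+WA^T\|_{WW^T}^2\lesssim\ell\|A\|_2^2\qquad\text{if }\|W\|\le2.\tag{6}$$

For (4), use that inversion reverses order and that $\operatorname{tr}(AMAM)$ increases with $A\ge0$, and then rescale $t$.

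For (5), diagonalize $B$, with eigenvalues $\lambda_u$. The AM–GM inequality gives
$$\|M\|_B^2\ge\sum_{u,v}\frac{M_{uv}^2}{\eta+(\lambda_u+\lambda_v)/2},$$
and (5) follows by Cauchy–Schwarz. This also shows that $\|M\|_2^2\le5\|M\|_B^2$ when $\|B\|\le4$.

The left side of (6) is at most $4\|A\|_2^2\int_\eta^\infty\frac{4\,dt}{t(4+t)}$, which proves (6).

For $\{i,j,k\}=\{0,1,2\}$ let $W_i=(W_{ij}\ \ W_{ik})$, a matrix with rows indexed by $V_i$. Define six *entropies*:
$$E_i=\operatorname{tr}\phi(W_iW_i^T),\qquad E_{ij}=E_{ji}=\operatorname{tr}\phi(W_{ij}W_{ij}^T).$$

**Lemma 5.** Let $E$ be any of the six entropies.

(a) We have $0\le E\lesssim\ell\mathfrak m$, and $E$ is convex in each $\mu_i$. Moreover, $E_i$ is jointly convex in $(\mu_j,\mu_k)$, and
$$|D_jD_kE_i|\le(D_j^2E_{ij})^{1/2}(D_k^2E_{ik})^{1/2}.$$

(b) $|D_aE|+|D_bE|\lesssim\ell\big(\sum|\dot a|\mu_0+\sum|\dot b|\mu_1\big)$.

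(c) $|D_wD_{w'}E|\lesssim\ell\Phi$.

(d) For every good pair, $|D_wD_iE|\lesssim\ell\,\Phi^{1/2}(D_i^2E)^{1/2}$.

*Proof.* Write $E=\operatorname{tr}\phi(B)$ with $B=WW^T$. By (2), $\|W\|\le2$. Since $\phi(0)=0$, we may transpose $W$ whenever convenient. Assertions involving a variable on which $E$ does not depend are trivial.

(a) The size bound follows from $\phi(t)\lesssim\ell t$. If $V_i$ is among the columns of $W$, then $B$ is affine in $\mu_i$, so
$$D_i^2E=\|Wh_iW^T\|_B^2\ge0.$$
For $E_i$, the matrix $B=W_{ij}W_{ij}^T+W_{ik}W_{ik}^T$ is linear in $(\mu_j,\mu_k)$. This gives joint convexity and $D_jD_kE_i=\langle D_jB,D_kB\rangle_B$. Now use Cauchy–Schwarz and (4).

(b) Put $V_0$ among the rows. Then $D_aW=k_aWS$ and $D_a^2W=k_a^2WS'$ for diagonal contractions $S,S'$. For any diagonal $k$ supported on $V_0$ and any contraction $S$, (1) gives
$$|\operatorname{tr}(\phi'(B)kWSW^T)|=|\operatorname{tr}(kWS\phi'(W^TW)W^T)|\lesssim\ell\sum|k|a\mu_0.\tag{7}$$
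Take $k=k_a$. The argument for $b$ is the same.

(c) We have
$$D_wD_{w'}E=\langle D_wB,D_{w'}B\rangle_B+2\operatorname{tr}\big(\phi'(B)(D_wW)(D_{w'}W)^T\big)+2\operatorname{tr}\big(\phi'(B)(D_wD_{w'}W)W^T\big).$$
By (2), $\|D_wW\|_2^2\lesssim\Phi$. Together with (6), this bounds the first two terms by $C\ell\Phi$.

If $w=w'$, the last term is bounded by (7), or its analogue for $b$, with $k=k_w^2$. If $w\ne w'$, it vanishes unless $W$ or $W^T$ contains the block $\kappa X$. In that case orient $W$ so that $D_aD_bW=\frac14k_aWk_b$. The term is then $\lesssim\ell\|k_aW\|_2\|Wk_b\|_2\lesssim\ell\Phi$.

(d) Put $V_i$ among the columns and let $M=D_iB$. Because $(w,i)$ is good, the columns indexed by $V_i$ depend on $w$ only through row factors. Hence $D_wM=kM+Mk$, where $k=\pm k_w/2$ or $k=0$. Therefore
$$D_wD_iE=\langle D_wB,M\rangle_B+\operatorname{tr}MN,\qquad N=\phi'(B)k+k\phi'(B).$$
The first term is handled by (6). In an eigenbasis of $B$,
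$$\operatorname{tr}((B+\eta)N^2)=\sum_{u,v}(\lambda_u+\eta)\big(\phi'(\lambda_u)+\phi'(\lambda_v)\big)^2k_{uv}^2\lesssim\ell^2\sum_{u,v}(\lambda_u+\lambda_v)k_{uv}^2 .$$
The last sum equals $2\|kW\|_2^2\lesssim\Phi$. Apply (5). ∎

Define
$$J_i^\eta=D_i^2E_i=\|W_i^Th_iW_i\|^2_{W_i^TW_i},\qquad J_i=\sum_{n\ge0}2^{-n}J_i^{\eta_n},\qquad\eta_n=4^{-n}\kappa^4 .$$
For a fixed direction, $W_i^Th_iW_i$ does not depend on $\mu_i$. So by (4), $J_i$ does not increase when $\mu_i$ increases and the rest of the state is fixed.

### 2.3. The trace inequality

The weights cancel in the cyclic product, so
$$T:=\sum_{x,y,z}F(x,y)G(y,z)H(z,x)\,\dot\mu_0(x)\dot\mu_1(y)\dot\mu_2(z)=\operatorname{tr}(h_0Xh_1Yh_2Z).$$

**Lemma 6.** If the state is admissible and $|h_i|\le1$ for each $i$, then
$$|T|\lesssim J_0+J_1+J_2+J_2^{1/2}\big(\|Xh_1Y\|_2+\|Zh_0X\|_2\big).$$

*Proof.* Take singular value decompositions with positive singular values:
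$$\kappa X=\sum x_\alpha e_\alpha\tilde e_\alpha^T,\qquad Y=\sum y_\beta f_\beta\tilde f_\beta^T,\qquad Z=\sum z_\gamma g_\gamma\tilde g_\gamma^T.$$
The matrices $A^{(1)}_{\alpha\beta}=\tilde e_\alpha^Th_1f_\beta$, $A^{(2)}_{\beta\gamma}=\tilde f_\beta^Th_2g_\gamma$ and $A^{(0)}_{\gamma\alpha}=\tilde g_\gamma^Th_0e_\alpha$ are contractions, and
$$T=\kappa^{-1}\sum_{\alpha,\beta,\gamma}x_\alpha y_\beta z_\gamma A^{(1)}_{\alpha\beta}A^{(2)}_{\beta\gamma}A^{(0)}_{\gamma\alpha}.\tag{8}$$

Apply (5) with $B=W_1^TW_1$ and $M=W_1^Th_1W_1$. Let $N$ be symmetric, with zero diagonal blocks and with $V_0\times V_2$ block $\sum n_{\alpha\beta}e_\alpha\tilde f_\beta^T$. Then $N^2$ is block diagonal, and
$$\operatorname{tr}MN=2\sum x_\alpha y_\beta A^{(1)}_{\alpha\beta}n_{\alpha\beta},\qquad\operatorname{tr}((B+\eta)N^2)=\sum(x_\alpha^2+y_\beta^2+2\eta)n_{\alpha\beta}^2 .$$
Optimizing over $n_{\alpha\beta}$ gives
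$$\sum_{\alpha,\beta}\frac{x_\alpha^2y_\beta^2}{x_\alpha^2+y_\beta^2+2\eta}|A^{(1)}_{\alpha\beta}|^2\le J_1^\eta .$$

Put $\theta(t)=\min(1,t/\kappa)$. Given $t>0$, the least $n\ge0$ with $2^{-n}\kappa\le t$ satisfies $\eta_n\le t^2$ and $2^{-n}\ge\theta(t)/2$. Hence
$$\sum_{\alpha,\beta}\theta\big(\max(x_\alpha,y_\beta)\big)\min(x_\alpha,y_\beta)^2|A^{(1)}_{\alpha\beta}|^2\lesssim J_1.\tag{9}$$
The same argument gives the analogous bounds by $J_0$ and $J_2$.

Split (8) according to which of $x_\alpha,y_\beta,z_\gamma$ is largest, breaking ties in that order. Once the index of the largest value is fixed, the other two indices range over a product set. We can therefore use that the matrix joining those two indices is a contraction.

The part where $x_\alpha$ is largest is at most
$$\sum_\alpha\frac{x_\alpha}\kappa\Big(\sum_{y_\beta\le x_\alpha}y_\beta^2|A^{(1)}_{\alpha\beta}|^2\Big)^{1/2}\Big(\sum_{z_\gamma\le x_\alpha}z_\gamma^2|A^{(0)}_{\gamma\alpha}|^2\Big)^{1/2}.$$
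Admissibility gives $x_\alpha\le2\kappa$, so $x_\alpha/\kappa\le2\theta(x_\alpha)$. By (9), this part is $\lesssim(J_0J_1)^{1/2}$.

The part where $y_\beta$ is largest is at most
$$\sum_\beta\frac{y_\beta}\kappa\Big(\sum_{x_\alpha\le y_\beta}x_\alpha^2|A^{(1)}_{\alpha\beta}|^2\Big)^{1/2}\Big(\sum_{z_\gamma\le y_\beta}z_\gamma^2|A^{(2)}_{\beta\gamma}|^2\Big)^{1/2}.$$
The terms with $y_\beta\le\kappa$ contribute $\lesssim(J_1J_2)^{1/2}$. For the other terms $\theta(y_\beta)=1$. Since
$$\kappa^{-2}\sum x_\alpha^2y_\beta^2|A^{(1)}_{\alpha\beta}|^2=\|Xh_1Y\|_2^2,$$
Cauchy–Schwarz bounds their contribution by $C\|Xh_1Y\|_2J_2^{1/2}$.

The part where $z_\gamma$ is largest is symmetric. ∎

### 2.4. Resolvent energies

It remains to control $Xh_1Y$. For $|r|\le1/4$ define, at and near admissible states,
$$S_r=(1-r^2X^TX)^{-1},\qquad\Psi=\Psi_r=\operatorname{tr}\big(YY^T(S_r-1)\big).$$
At admissible states $0\le\Psi\le\mathfrak m$. The function $\Psi$ is linear in $\mu_2$.

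**Lemma 7.** Take $\eta=\kappa^4$ in the entropies. The following hold at every admissible state.

(a) We have $D_0^2\Psi\ge0$ and $D_1^2\Psi\ge\|D_1(rXS_rY)\|_2^2$.

(b) If the states obtained by replacing $\mu_1$ with $\mu_1\pm t\dot\mu_1$ are admissible, then the average of $\Psi$ over these two states is at least $\Psi+\frac{t^2}2D_1^2\Psi$.

(c) With $\ell$ replaced by $1$, the function $\Psi$ satisfies Lemma 5(b) and (c). It also satisfies Lemma 5(d) for the pairs $(a,1)$ and $(b,0)$.

(d) We have
$$|D_wD_2\Psi|\lesssim(D_2^2E_{12})^{1/2}\Phi^{1/2},\qquad|D_0D_2\Psi|\lesssim(D_2^2E_{12})^{1/2}\big(D_0^2\Psi+D_0^2E_{01}\big)^{1/2}.$$

*Proof.* Let $V=V_0\sqcup V_1$, with measure $\nu=(a\mu_0,b\mu_1)$. Let $\mathcal H=\ell^2(V\times V_2,\nu\otimes\mu_2)$. Put
$$P=\begin{pmatrix}0&a^{-1}F\mu_1\\ b^{-1}F^T\mu_0&0\end{pmatrix},\qquad\mathbf X=\nu^{1/2}P\nu^{-1/2}=\begin{pmatrix}0&X\\X^T&0\end{pmatrix},\qquad U=\begin{pmatrix}0\\G\end{pmatrix},$$
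and let $u=(1-rP)^{-1}U$.

The operator $P$ is self-adjoint on $\mathcal H$. By admissibility, it has norm at most $2$ both on $\mathcal H$ and on $\ell^\infty$. In particular $|u-U|\le1$ pointwise. Also
$$\nu^{1/2}u\,\mu_2^{1/2}=\begin{pmatrix}rXS_rY\\S_rY\end{pmatrix}.\tag{10}$$
Thus $\Psi=\langle U,u-U\rangle_{\mathcal H}$. This is the maximum, attained at $f=u$, of the concave quadratic function
$$\mathcal L(f)=r\langle f,Pf\rangle_{\mathcal H}-\|f-U\|_{\mathcal H}^2.$$
Explicitly,
$$\mathcal L(f)=\sum_z\mu_2\Big[2r\sum_{x,y}F\mu_0\mu_1f(x,z)f(y,z)-\sum_xa\mu_0f(x,z)^2-\sum_yb\mu_1\big(f(y,z)-G(y,z)\big)^2\Big].$$
So $\mathcal L(f)$ is affine in each of the three pairs $(\mu_0,b)$, $(\mu_1,a)$ and $(a,b)$.

Move one of these pairs along a line, with derivative $D$, and write $\mathcal L_t=\mathcal L+t\mathcal L'$. Then $D\Psi=\mathcal L'(u)$. Differentiating the critical point equation gives $d\mathcal L'(u)[f]=2\langle Du,(1-rP)f\rangle_{\mathcal H}$ for every $f$. Hence
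$$D^2\Psi=2\langle Du,(1-rP)Du\rangle_{\mathcal H},\qquad\|Du\|_{\mathcal H}^2\le D^2\Psi\le3\|Du\|_{\mathcal H}^2.\tag{11}$$

(a) This follows from (10) and (11), because $\nu|_{V_0}$ does not depend on $\mu_1$.

(b) Take $D=D_1$. The average is at least
$$\tfrac12\sum_\pm\mathcal L_{\pm t}(u\pm tDu)=\Psi+t^2\langle Du,(1-rP)Du\rangle_{\mathcal H}.$$

(c) Since $D_wP=-k_wP$, we have
$$D_w\Psi=-\langle k_w(u-U),u-U\rangle_{\mathcal H},\qquad D_wu=-(1-rP)^{-1}k_w(u-U).$$
The bound $|u-U|\le1$ gives the estimate for first derivatives. It also gives $\|k_w(u-U)\|_{\mathcal H}^2\le\Phi$, so $D_w^2\Psi\lesssim\Phi$ by (11). The mixed derivatives are bounded by Cauchy–Schwarz, since (11) shows that the Hessian is positive semidefinite in each of the three pairs.

(d) Suppose that $D\Psi=\operatorname{tr}(YY^TN)$, with $N$ symmetric and independent of $\mu_2$. Then $D_2D\Psi=\operatorname{tr}(Yh_2Y^TN)$, and (5) gives
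$$|D_2D\Psi|^2\le D_2^2E_{12}\,\big(\|NY\|_2^2+\kappa^4\|N\|_2^2\big).$$

For $D=D_w$, the matrix $N$ is the $V_1\times V_1$ block of $-\mathbf Ak_w\mathbf A$, where $\mathbf A=r\mathbf X(1-r\mathbf X)^{-1}$ is a contraction. Hence $\|NY\|_2\le\|k_w(u-U)\|_{\mathcal H}\le\Phi^{1/2}$. By (2), also $\|N\|_2\le\|k_w\mathbf X\|_2\le\kappa^{-1}\Phi^{1/2}$.

For $D=D_0$, we have $N=D_0S_r=r^2S_rX^Th_0XS_r$. Hence
$$\kappa^4\|N\|_2^2\lesssim\|\kappa^2X^Th_0X\|_2^2\le5D_0^2E_{01}.$$
Finally, $NY=D_0(S_rY)$, and $\nu|_{V_1}$ does not depend on $\mu_0$. So (10) and (11) give $\|NY\|_2^2\le D_0^2\Psi$. ∎

**Lemma 8.** Let $\mathcal I$ denote integration against a positive measure on a family of admissible states with directions, all with the same $\delta$. If $\mathcal I(\|Xh_1Y\|_2^2)<\infty$, then
$$\mathcal I(\|Xh_1Y\|_2^2)\lesssim L^2\sup_{|r|\le1/4}\mathcal I(D_1^2\Psi_r)+\mathcal I(J_1).$$

*Proof.* We may assume that the right side is finite. Write $\|A\|_{\mathcal I}=\mathcal I(\|A\|_2^2)^{1/2}$. Expand
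$$\Gamma(r):=D_1(rXS_rY)=\sum_{n\ge0}r^{2n+1}C_n,\qquad C_n=D_1\big((XX^T)^nXY\big).$$
Here $C_0=Xh_1Y$. Put $M=D_1(XX^T)=Xh_1X^T$. Since $\kappa^2M$ is a block of $W_1^Th_1W_1$, we have $\kappa^4\|M\|_2^2\le5J_1$.

The product rule and the bounds $\|XX^T\|,\|XY\|\le4$ give
$$\|C_n\|_2\le4^n(\|C_0\|_2+n\|M\|_2).$$
So for $|r|\le1/4$, the sum of the terms with $n>N$ has $\mathcal I$-norm at most $2^{-N}(\|C_0\|_{\mathcal I}+\|M\|_{\mathcal I})$.

Bernstein's inequality states that $|q'(0)|\le4\deg(q)\max_{[-1/4,1/4]}|q|$ for every polynomial $q$. By duality it also holds for vector-valued polynomials. Applying it to the sum of the terms with $n\le N$ gives
$$\|C_0\|_{\mathcal I}\le4(2N+1)\Big(\sup_r\|\Gamma(r)\|_{\mathcal I}+2^{-N}\big(\|C_0\|_{\mathcal I}+\|M\|_{\mathcal I}\big)\Big).$$
Choose $N\lesssim L$ with $4(2N+1)2^{-N}\le\kappa^2$. Absorb the term containing $C_0$ into the left side, and use Lemma 7(a). ∎

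Below, an *energy* $e$ is either an entropy or some $\Psi_r$. In the second case we read $\ell=1$. For functions $F,G,H$ we put
$$m=\|F\|_{L^1}+\delta\|G\|_{L^1}+\delta\|H\|_{L^1}.$$

## 3. The dyadic estimate

**Proposition 9.** If $F,G,H$ are real dyadic step functions bounded by $1$, then $\sum_Q|\Lambda_Q|\lesssim L^3m$.

*Proof.* Suppose the functions are constant on dyadic squares of side $2^{-M}$. Only the levels $k<M$ contribute.

For $Q\in\mathcal Q_k$ with $k\le M$, let $V_i$ be the set of dyadic intervals of length $2^{-M}$ in $I_i$. Let $\mu_i$ be the uniform probability on $V_i$. Define
$$a_Q(x)=\max\Big(\delta,\max_{I\supset I_1}\frac1{|I|}\int_I|F(x,y)|\,dy\Big),\qquad b_Q(y)=\max\Big(\delta,\max_{I\supset I_0}\frac1{|I|}\int_I|F(x,y)|\,dx\Big),$$
where $I$ ranges over dyadic subintervals of $[0,1)$.

For $k<M$ take the direction $\dot\mu_i=\mathbf h_{I_i}\mu_i$, $\dot a=\dot b=0$. Set
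$$\mathcal I(q)=\sum_{k<M}4^{-k}\sum_{Q\in\mathcal Q_k}q(Q).$$
Then $\sum_Q|\Lambda_Q|=\mathcal I(|T|)$.

**Telescoping.** Any two intervals of $Q$ determine the third. If $|f|\le1$, the weak $(1,1)$ inequality for the dyadic maximal function $f^*$ gives $\int(f^*-\delta)_+\le L\|f\|_{L^1}$. Apply this to the fibres of $F$ and use (3). For every $k\le M$ we get
$$4^{-k}\sum_{Q\in\mathcal Q_k}\big(\omega(Q)+\mathfrak m(Q)\big)\lesssim Lm.\tag{12}$$

For $t\in(-1,1)^3$, the state with measures $\mu_i+t_i\dot\mu_i$ and weights $a_Q,b_Q$ is admissible. Let $e_Q(t)$ be the value of an energy at this state. It extends continuously to the closed cube.

The four children $Q'$ of $Q$ correspond to the signs $\epsilon\in\{\pm1\}^3$ with $\epsilon_0\epsilon_1\epsilon_2=1$. Put
$$\Box e(Q)=\tfrac14\sum_\epsilon e_Q(\epsilon)-e_Q(0).$$
After deleting points of mass zero, $e_Q(\epsilon)$ is the energy with the child's measures and the parent's weights. Passing to the child's weights increases $a$ and $b$, and so preserves admissibility. Integrating Lemma 5(b) or Lemma 7(c) along this change gives
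$$\tfrac14\sum_\epsilon|e_Q(\epsilon)-e_{Q'}(0)|\lesssim\ell\Big(\tfrac14\sum_{Q'}\omega(Q')-\omega(Q)\Big).$$
Both $e$ and $\omega$ now telescope, and (12) yields
$$\mathcal I(\Box e)\lesssim\ell Lm.\tag{13}$$

**The entropies.** For fixed $\epsilon_i$, the pair $(\epsilon_j,\epsilon_k)$ has mean zero. By joint convexity, $\Box E_i$ is therefore at least the midpoint gap obtained by changing only $\mu_i$ to $\mu_i\pm\dot\mu_i$.

Along that segment, $W_i^TW_i$ is at most twice its central value. By (4), the second derivative of $E_i$ along the segment is at least $J_i^\eta/2$. Thus $\Box E_i\ge J_i^\eta/4$. Since $\log(e/\eta_n)\lesssim L+n$, (13) gives
$$\mathcal I(J_i)\lesssim L^2m.$$

**The resolvent energies.** Take $\eta=\kappa^4$ and put $\widetilde\Psi=\Psi_r+C(E_{01}+E_{12})$. If $C$ is a large absolute constant, Lemma 7(d) gives, in every direction,
$$(D_0+D_2)^2\widetilde\Psi=D_0^2\Psi+2D_0D_2\Psi+C(D_0^2E_{01}+D_2^2E_{12})\ge0 .$$
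So $\widetilde\Psi$ is jointly convex in $(\mu_0,\mu_2)$.

Average first over $(\epsilon_0,\epsilon_2)$ with $\epsilon_1$ fixed. Then use the convexity of the entropies in $\mu_1$, and Lemma 7(b) with $t\uparrow1$. This gives $\Box\widetilde\Psi\ge\frac12D_1^2\Psi_r$. By (13), $\mathcal I(D_1^2\Psi_r)\lesssim L^2m$, uniformly in $r$.

Lemma 8 and the mirror symmetry now give
$$\mathcal I(\|Xh_1Y\|_2^2)+\mathcal I(\|Zh_0X\|_2^2)\lesssim L^4m.$$
Lemma 6 and Cauchy–Schwarz complete the proof. ∎

## 4. The Euclidean estimate

In this section constants may depend on $d$. Let $g_s(t)=(2\pi s)^{-d/2}e^{-|t|^2/(2s)}$. For $c=(c_0,c_1,c_2)\in(\mathbb R^d)^3$ and $1\le n\le d$ put
$$T_n(s,c)=\iiint F(x,y)G(y,z)H(z,x)\,\partial_ng_s(c_0-x)\,\partial_ng_s(c_1-y)\,\partial_ng_s(c_2-z)\,dx\,dy\,dz.$$
For $\lambda\ge1$ put
$$\mathcal S_\lambda(F,G,H)=\sum_n\int_0^\infty\!\!\int s^{3/2}|T_n(s,c)|\,g_{\lambda s}(c_0+c_1+c_2)\,dc\,\frac{ds}s .$$

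**Proposition 10.** If $F,G,H$ are real, compactly supported dyadic step functions on $\mathbb R^{2d}$ bounded by $1$, then $\mathcal S_\lambda\lesssim\lambda^4L^4m$.

*Proof.* **Step 1: three flows of states.** Choose a finite family of congruent dyadic cubes in $\mathbb R^d$ such that the functions are constant on products of these cubes and vanish elsewhere. Let each $V_i$ be a copy of this family. For $t\in\mathbb R^d$, let $\pi_s(t)$ be the vector of integrals of $g_s(t-\cdot)$ over the cubes. Then
$$2^{-d/2}\pi_s\le\pi_{2s},\qquad\sqrt s\,|\partial_n\pi_s|\lesssim\pi_{2s}.\tag{14}$$

Fix $v\in\{0,1,2\}$. Using five centres $c_0,c_1,c_2,c_a,c_b$, define
$$\mu_v=2^{-d/2}\pi_s(c_v),\qquad\mu_i=\pi_{2s}(c_i)\quad(i\ne v),$$
$$a(x)=\delta+\sum_y|F(x,y)|\,\pi_{2s}(c_a)(y),\qquad b(y)=\delta+\sum_x|F(x,y)|\,\pi_{2s}(c_b)(x).$$
We differentiate in the five centres independently. We then always evaluate at $c_a=c_1$ and $c_b=c_0$, where the state is admissible.

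For each $n$, choose the direction obtained by differentiating every component of the state in the $n$th coordinate of its own centre. Fix $0<s_0<s_1<\infty$ and put
$$[q]_s=\int q\,g_{\lambda s}(c_0+c_1+c_2)\,dc,\qquad\mathcal I(q)=\mathcal I_v(q)=\sum_n\int_{s_0}^{s_1}[q]_s\,ds.$$

Every energy is a smooth function of the entries of $X,Y,Z$ that vanishes at zero. For $s\in[s_0,s_1]$, each derivative of $\pi_s(t)$ is bounded by a polynomial in $|t|$ times $\pi_s(t)$. So the entries of $W_{ij}$ and their derivatives have Gaussian decay in $(c_i,c_j)$. This makes the integrals of the energies and their derivatives finite, as well as that of $\|Xh_1Y\|_2^2$. It also justifies the differentiations and integrations by parts below.

Integrating (3) gives $[\mathfrak m]_s\lesssim m$. We also claim that
$$\mathcal I(\Phi)\lesssim Lm.\tag{15}$$
As a function of $(s,c_1)$, the function $f_x=a(x)-\delta$ takes values in $[0,1]$ and solves $\partial_sf_x=\Delta f_x$. Let $\phi_\delta$ be given by the formula in Section 2.2. Then
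$$\int_{s_0}^{s_1}\!\!\int\frac{|\nabla f_x|^2}{f_x+\delta}\,dc_1\,ds\le\int\phi_\delta(f_x)\,dc_1\Big|_{s=s_0}\le L\int|F(x,y)|\,dy.$$
In $\mathcal I(\Phi)$, integration in $c_2$ and $c_0$ multiplies this by at most the volume of the cube $x$. Summing over $x$, and arguing likewise for $b$, proves (15).

**Step 2: a summation inequality.** We show that for every energy $e$ and any distinct $j,k\in\{0,1,2\}$,
$$\mathcal I\Big(\sum_{i=0}^2D_i^2e\Big)\lesssim\ell m+\lambda\,\mathcal I\Big(|D_jD_ke|+\sum_{w,w'}|D_wD_{w'}e|+\sum_{(w,i)\text{ good}}|D_wD_ie|\Big).\tag{16}$$

For $u\in\{0,1,2,a,b\}$, write $\partial_u$ for differentiation in the $n$th coordinate of $c_u$. Each component of the state solves $2\partial_sf=\sigma_u\Delta f$ in its own centre, with $\sigma_u\in\{1,2\}$. The chain rule and the heat equation for $g_{\lambda s}$ give
$$2\frac d{ds}[e]_s=\sum_n\Big[\lambda\partial_2^2e+\sum_u\sigma_u\partial_u^2e-\sum_u\sigma_uD_u^2e\Big]_s.\tag{17}$$
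Moreover, $\partial_u\partial_{u'}e=D_uD_{u'}e$ whenever $u\ne u'$.

Write $\mathcal D\equiv\mathcal D'$ if $[\mathcal De]_s=[\mathcal D'e]_s$. The Gaussian weight depends only on $c_0+c_1+c_2$. Integration by parts therefore gives, for every $u$,
$$(\partial_0+\partial_b)\partial_u\equiv(\partial_1+\partial_a)\partial_u\equiv\partial_2\partial_u.\tag{18}$$
Let $\mathcal G$ be the span of $\partial_a\partial_b$ and the four monomials $\partial_w\partial_i$ with $(w,i)$ good. By (18),
$$\partial_a^2\equiv\partial_a\partial_2-\partial_a\partial_1,\qquad\partial_a\partial_0\equiv\partial_a\partial_2-\partial_a\partial_b,$$
and similarly for $\partial_b^2$ and $\partial_b\partial_1$. So every quadratic monomial containing $\partial_a$ or $\partial_b$ is equivalent to an element of $\mathcal G$. By (18) again, each $\partial_i^2$ is equivalent to $\partial_j\partial_k$ plus an element of $\mathcal G$. All the coefficients involved are absolute constants.

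Substitute these relations in (17), integrate in $s$, and use $0\le[e]_s\lesssim\ell m$. This proves (16).

**Step 3: three applications of (16).** First take $e=E_{ij}$, and let $k$ be the third index, so that $D_jD_ke=0$. Write $A$ for the left side of (16). Lemma 5 and (15) give
$$A\lesssim\lambda\ell Lm+\lambda\ell(Lm)^{1/2}A^{1/2}.$$
Hence
$$\mathcal I(D_i^2E_{ij}+D_j^2E_{ij})\lesssim\lambda^2\ell^2Lm.\tag{19}$$

Next take $e=E_i$, with $j,k$ the other two indices. Lemma 5(a) and (19) control $D_jD_ke$, and the remaining terms are treated as before. We obtain $\mathcal I(J_i^\eta)\lesssim\lambda^3\ell^2Lm$. Summing over the values $\eta_n$ gives
$$\mathcal I(J_i)\lesssim\lambda^3L^3m.\tag{20}$$

Finally take $e=\Psi_r$ and $(j,k)=(0,2)$. Put $A=\mathcal I(D_0^2\Psi+D_1^2\Psi)$ and $B=\lambda^2L^3m$. By Lemma 7, (15), and (19) with $\eta=\kappa^4$,
$$A\lesssim\lambda B^{1/2}(A+B)^{1/2}.$$
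So $A\lesssim\lambda^4L^3m$, uniformly in $r$. Lemma 8 and the mirror symmetry give
$$\mathcal I(\|Xh_1Y\|_2^2)+\mathcal I(\|Zh_0X\|_2^2)\lesssim\lambda^4L^5m.\tag{21}$$
The bounds (20) and (21) hold for each $v$, uniformly in $s_0$ and $s_1$.

**Step 4: conclusion.** Apply Lemma 6 to the state with $\mu_i=\pi_{2s}(c_i)$ for all three $i$, and with the same weights $a,b$. Use the directions
$$\dot\mu_i=\varepsilon_d\sqrt s\,2^{-d/2}\partial_n\pi_s(c_i).$$
By (14), $|h_i|\le1$ if $\varepsilon_d>0$ is small enough. The quantity $T$ is then a fixed nonzero multiple of $s^{3/2}T_n$.

Replacing $\mu_i$ by the smaller vector $2^{-d/2}\pi_s(c_i)$ can only increase $J_i$. So $J_i$ is at most $\varepsilon_d^2s$ times its value in the flow $v=i$.

The matrix $Xh_1Y=(\mu_0/a)^{1/2}F\dot\mu_1G\mu_2^{1/2}$ does not depend on $\mu_1$. Its squared norm is therefore $\varepsilon_d^2s$ times its value in the flow $v=1$. The same holds for $Zh_0X$ with $v=0$.

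Integrate the inequality of Lemma 6 against $g_{\lambda s}(c_0+c_1+c_2)\,dc\,ds/s$ and sum over $n$. Cauchy–Schwarz, (20) and (21) give the bound $C\lambda^4L^4m$. Now let $s_0\to0$ and $s_1\to\infty$. ∎

## 5. Proofs of the theorems

### Strong bounds and Theorem 2

Let $\mathcal S$ be either $\sum_Q|\Lambda_Q|$, with $q=3$, or $\lambda^{-4}\mathcal S_\lambda$, with $q=4$. In both cases $\mathcal S$ is cyclically symmetric and is a seminorm in each argument.

Suppose three real step functions are bounded by $1$ and have supports of measure at most $2^{j_0}\tau$, $2^{j_1}\tau$, $2^{j_2}\tau$. Put $\Delta=\max j_i-\min j_i$. Rotate the functions so that the least $j_i$ comes first, and take $\delta=2^{-\Delta-1}$. Propositions 9 and 10 give
$$\mathcal S\lesssim(1+\Delta)^q\,2^{\min j_i}\tau\le(1+\Delta)^q\,2^{-\Delta/p^*}\prod_i(2^{j_i}\tau)^{1/p_i}.\tag{22}$$

Now let $F,G,H$ be arbitrary real step functions on a common grid whose cells have measure $\tau$. Order the cells by decreasing $|F|$. For $j\ge0$, let $F^{(j)}$ be the restriction of $F$ to the cells numbered $2^j,\dots,2^{j+1}-1$. Then
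$$\sum_j2^j\tau\,\|F^{(j)}\|_{L^\infty}^{p_0}\le2\|F\|_{L^{p_0}}^{p_0}.$$
Decompose $G$ and $H$ in the same way, and apply (22) to each triple of pieces.

For fixed $(j_1-j_0,j_2-j_0)$, sum over $j_0$ by Hölder's inequality. There are $O(1+\Delta)$ such pairs with a given $\Delta$. Since $\sum_{\Delta\ge0}(1+\Delta)^{q+1}2^{-\Delta/p^*}\lesssim(p^*)^{q+2}$, we obtain
$$\mathcal S(F,G,H)\lesssim(p^*)^{q+2}\|F\|_{L^{p_0}}\|G\|_{L^{p_1}}\|H\|_{L^{p_2}}.\tag{23}$$

By Hölder's inequality, each $\Lambda_Q$ and each $T_n(s,c)$ is continuous on $L^{p_0}\times L^{p_1}\times L^{p_2}$. Density and Fatou's lemma extend (23) to all real inputs. Complex inputs are split into real and imaginary parts. This proves Theorem 2. ∎

### Theorem 3

We use the convention $\widehat f(\xi)=\int f(t)e^{-it\cdot\xi}\,dt$. Choose a radial $\chi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $\int_0^\infty\chi(\sqrt s\,\xi)\,ds/s=1$ for $\xi\ne0$. Writing $\zeta=\sqrt s\,\xi$, define
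$$\widehat{\rho_{n,s}}(\xi)=\widehat K(\xi)\,\chi(\zeta)\,e^{3|\zeta|^2/2}\,\frac{(i\zeta_n)^3}{\zeta_1^6+\dots+\zeta_d^6}.$$
The Mikhlin bounds imply
$$|\rho_{n,s}(t)|\lesssim s^{-d/2}(1+|t|/\sqrt s)^{-d-9}\lesssim\sum_{j\ge0}2^{-9j}g_{4^js}(t).$$

We have $\iint T_n(s,c_0,c_1,t-c_0-c_1)\,dc_0\,dc_1=(\partial_n^3g_{3s}*\Theta)(t)$. Plancherel's theorem therefore gives
$$\langle K,\Theta\rangle=\sum_n\int_0^\infty\!\!\int s^{3/2}T_n(s,c)\,\rho_{n,s}(c_0+c_1+c_2)\,dc\,\frac{ds}s .$$
Thus $|\Lambda_K|\lesssim\sum_j2^{-9j}\mathcal S_{4^j}$. The bound (23) for $\mathcal S_{4^j}$ grows like $2^{8j}$, so the series converges and gives the theorem. ∎

### Theorem 1

We use transference in the manner of Calderón. For $\tau=0.\tau_1\tau_2\ldots$ in binary, put $t=0.\tau_1\tau_3\ldots$ and $s=0.\tau_2\tau_4\ldots$. Define $A_1\tau=(s,t)$ and $A_2\tau=(t,0)$. Up to null sets, both maps are $\oplus$-homomorphisms, $A_1$ preserves measure, and
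$$\mathbf 1_{[0,2^{-k})}(s)\,\mathbf h_{[0,2^{-k})}(t)=\mathbf h_{[0,4^{-k})}(\tau).$$

Take finitely many nonzero coefficients $\epsilon_S$ with $|\epsilon_S|\le1$. Let $\epsilon_k$ be the function equal to $\epsilon_S$ on each square $S$ of side $2^{-k}$. Then
$$\sum_S\epsilon_S\Lambda_{\mathrm W,S}=\sum_k4^k\iint\epsilon_k(w)F_1(w\oplus A_1\tau)F_2(w\oplus A_2\tau)F_3(w)\,\mathbf h_{[0,4^{-k})}(\tau)\,d\tau\,dw .$$
Replace $w$ by $w\oplus A_1x\oplus A_2y$, average over $x,y\in[0,1)$, and substitute $\tau=x\oplus y\oplus z$. The three functions become
$$F^w(x,y)=F_3(w\oplus A_1x\oplus A_2y),$$
$$G^w(y,z)=F_1(w\oplus A_1(y\oplus z)\oplus A_2y),\qquad H^w(z,x)=F_2(w\oplus A_1x\oplus A_2(x\oplus z)).$$
Moreover,
$$\mathbf h_{[0,4^{-k})}(x\oplus y\oplus z)=\sum_{Q\in\mathcal Q_{2k}}\mathbf h_{I_0}(x)\mathbf h_{I_1}(y)\mathbf h_{I_2}(z).$$
For each $Q\in\mathcal Q_{2k}$, the coefficient $\epsilon_k(w\oplus A_1x\oplus A_2y)$ is constant on $I_0\times I_1$. Hence
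$$\sum_S|\Lambda_{\mathrm W,S}|\le\int_{[0,1)^2}\sum_Q|\Lambda_Q(F^w,G^w,H^w)|\,dw.$$
Apply Theorem 2 and then Hölder's inequality in $w$. Translation invariance gives $\int\|F^w\|_{L^{p_0}}^{p_0}\,dw=\|F_3\|_{L^{p_0}}^{p_0}$, and likewise for the other two functions. ∎

### Corollary 4

By the assumption on the kernels of $A_1$ and $A_2$, the function
$$\vartheta(t)=\int f_0(w)f_1(w+A_1t)f_2(w+A_2t)\,dw$$
is Schwartz. The form in question is $\langle K,\vartheta\rangle$. Put $\varphi_R(x,y)=e^{-(|x|^2+|y|^2)/R^2}$ and
$$F^w(x,y)=f_0(w-A_1x-A_2y)\,\varphi_R(x,y),$$
$$G^w(y,z)=f_1(w+A_1(y+z)-A_2y)\,\varphi_R(y,z),$$
$$H^w(z,x)=f_2(w-A_1x+A_2(x+z))\,\varphi_R(z,x).$$
Translating $w$ and evaluating a Gaussian integral gives, for some $c_d>0$,
$$\int\Lambda_K(F^w,G^w,H^w)\,dw=c_dR^{2d}\big\langle K,\ \vartheta\,e^{-2|\cdot|^2/(3R^2)}\big\rangle.$$
By Theorem 3 and Hölder's inequality in $w$, the left side has modulus at most $C_d(p^*)^6R^{2d}\prod_i\|f_i\|_{L^{p_i}}$. Divide by $R^{2d}$ and let $R\to\infty$. ∎

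## 6. Sharpness of the range

On the boundary of the Banach range some exponent is infinite. By cyclic symmetry we may assume $p_0=\infty$ and $1/p_1+1/p_2=1$. Let $\rho=2^{-M}$ be small.

**The dyadic form.** Take $G(y,z)=H(z,x)=\mathbf 1_{[0,\rho)}(z)$. Let $F(x,y)=(-1)^j$, where $j$ is the number of initial binary digits that $x$ and $y$ share. The product of the three norms is $\rho$.

For every dyadic interval $I$, the mean of $F(x,y)\mathbf h_I(x)\mathbf h_I(y)$ over $I\times I$ has modulus
$$\Big|-\tfrac12+\sum_{n\ge1}(-1)^n2^{-n-1}\Big|=\tfrac23.$$
So the triples $(I,I,[0,2^{-k}))$ with $k<M$ contribute $\frac23M\rho$ to $\sum_Q|\Lambda_Q|$.

**The Hilbert kernel.** Let $\varphi\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Take $G(y,z)=\varphi(y)\varphi(z/\rho)$ and $H(z,x)=\varphi(z/\rho)\varphi(x)$. Choose a smooth $F$ with $0\le F\le1$, compactly supported in $\{x+y\ge4\rho\}$, and equal to $1$ on $[-1,1]^2\cap\{x+y\ge5\rho\}$.

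The product of the norms is $O(\rho)$. The integrand of $\Lambda_K$ is nonnegative, and $\Lambda_K(F,G,H)\gtrsim\rho\log(1/\rho)$.

In both cases the estimate fails as $M\to\infty$. We make no sharpness claim for the particular form $\Lambda_{\mathrm W}$.
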